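\documentclass[12pt]{amsart}
\usepackage{a4,amsfonts,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{conj}{Conjecture}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\hG}{\hat G}
\newcommand{\hT}{\hat T}
\newcommand{\gt}{\mathfrak{t}}
\newcommand{\gd}{\mathfrak{d}}
\newcommand{\gu}{\hat{\mathfrak{u}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ad}{Ad}
\title{Galois distinction of the principal series}
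\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $E/F$ be a separable quadratic extension of nonarchimedean local fields and let $\bH$ be a quasisplit $F$-group which splits over $E$. Prasad has conjectured a description of the distinguished representations of $\bH(E)$ by their Langlands parameters; Broussous, Court\`es and Beuzart-Plessis settled the case of the Steinberg representation. We solve the problem for the whole principal series, with no restriction on the type of $\bH$, on the ramification of $E/F$ or on the characteristic. We identify the principal series part of the space of test functions on the symmetric space with the equivariant homology of a variety of parameters. This determines the multiplicity of every irreducible subquotient, and gives a closed formula for the tempered, generic and standard representations.
\end{abstract}
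\maketitle

\section{Introduction}

Let $F$ be a nonarchimedean local field of any characteristic, $E$ a separable quadratic extension of $F$, and $\bH$ a connected quasisplit reductive $F$-group; set $G=\bH(E)$. Given a character $\chi$ of $\bH(F)$, a smooth representation of $G$ is called {\em $\chi$-distinguished} when it carries a nonzero $(\bH(F),\chi)$-equivariant linear form.

It is natural to treat several forms of $\bH$ at once. Let $\sigma$ be the Galois involution of $G$, and set:
\[X=\{x\in G\sigma\mid x^2=1\}\subset G\rtimes\langle\sigma\rangle.\]
The group $G$ acts on $X$ by conjugation, with finitely many orbits. The stabilizers $H_x$ are the groups of $F$-points of the pure inner forms of $\bH$ which become trivial over $E$. Prasad has defined a quadratic character $\omega$ of these groups, and another quasisplit form $\bH^{op}$ of $\bH$; for $GL_n$ that form is $U_n$, and conversely. For $\pi$ of finite length, with contragredient $\pi^\vee$, set:
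\[m(\pi)=\sum_{x\in X/G}\dim\Hom_{H_x}(\pi^\vee,\omega).\]
When $\pi$ is unitary, $\pi^\vee$ can be replaced by $\pi$.

In \cite{pr}, Prasad predicted that the Steinberg representation is $\omega$-distinguished with multiplicity one. For split groups and tame extensions this was proved by Broussous and Court\`es (\cite{bc}, \cite{cou}), and in characteristic zero by Beuzart-Plessis (\cite{bp}). It is one case of a general conjecture (\cite{pr2}), which we abridge as follows. We write $S_\Phi$ for the centralizer of a parameter $\Phi$.

\begin{conj}[Prasad]
Let $\pi$ be an irreducible representation of $G$, with Langlands parameter $\Phi$ and enhancement $\rho\in\mathrm{Irr}(\pi_0(S_\Phi))$.
\begin{enumerate}
\item If $m(\pi)\neq0$, then $\Phi$ extends to a parameter $\phi$ of $\bH^{op}$.
\item If $\Phi$ extends, and $\pi$ is generic for a character trivial on the $F$-points of a maximal unipotent $F$-subgroup, then $\pi$ is $\omega$-distinguished.
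\item On generic $L$-packets, $m(\pi)$ is a weighted count of the extensions $\phi$, the weights being governed by the restriction of $\rho$ to $S_\phi$ and by the ramification of the base change map at $\phi$.
\end{enumerate}
\end{conj}

Generic representations are well understood for $GL_n$ and $U_n$ (\cite{mat}, \cite{flo}, \cite{bp2}) and for some groups of small rank (see for example \cite{ap}); some discrete packets of classical groups are treated in \cite{bw}. For groups of arbitrary type, Broussous (\cite{bro}) has studied the Iwahori-spherical discrete series when $E/F$ is unramified, and settled those given by characters of the Hecke algebra. The building method of \cite{cou} has been carried over to other symmetric spaces in \cite{wz}, still for the Steinberg representation.

From now on, assume that $\bH$ splits over $E$. The irreducible subquotients $\pi(\Phi,\rho)$ of the principal series of $G$, of arbitrary depth, are indexed by certain enhanced parameters, which we call {\em principal}. Each of them is a subrepresentation of a representation $\nabla(\Phi,\rho)$ whose contragredient is standard (see section 3). If $\phi$ extends $\Phi$, set:
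\[C_\phi=H^*_{S_\phi^\circ}(pt)\otimes_{H^*_{S_\Phi^\circ}(pt)}\C.\]
Thus $C_\phi$ is the algebra of invariant polynomials of $S_\phi^\circ$, modulo the ideal generated by those of $S_\Phi^\circ$ without constant term. It is a finite-dimensional representation of $\pi_0(S_\phi)$. We prove:

\begin{theo}\label{th1}
For every principal pair $(\Phi,\rho)$, we have:
\[m(\nabla(\Phi,\rho))=\sum_\phi\dim\Hom_{\pi_0(S_\phi)}(\rho,C_\phi),\]
where $\phi$ runs over the $S_\Phi$-conjugacy classes of extensions of $\Phi$ to a parameter of $\bH^{op}$.
\end{theo}

\begin{cor}\label{cor1}
Assertions {\rm(1)} and {\rm(2)} of the conjecture hold for every irreducible subquotient of the principal series, and theorem \ref{th1} gives the weights in {\rm(3)}. For the discrete series, $m(\pi(\Phi,\rho))=\sum_\phi\dim\rho^{S_\phi}$.
\end{cor}

Theorem \ref{th3} refines this formula: it separates the forms $H_x$ and gives the higher $\Ext$ groups. These results come from a description of the $G$-module $\cS(X)=C_c^\infty(X)$ itself. Let $\lambda$ be a character of the maximal torus and $\Lambda$ its Weyl orbit. The completion $r_\Lambda$ of the Jacquet functor at $\Lambda$ takes values in the modules over $\cA=\Ext^*(\cL,\cL)$, where $\cL$ is the Springer complex on the space $V$ of parameters with semisimple part $\lambda$. Let $p:\mathcal Y\to V$ be the variety of their extensions, defined in section 2 with an $L$-group which absorbs $\omega$, and set $\cK=p_!\C$.

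\begin{theo}\label{th2}
There is an isomorphism of $\cA$-modules:
\[r_\Lambda(\cS(X))\simeq\Ext^*(\cK,\cL).\]
\end{theo}

This also determines the multiplicities in the nongeneric packets (corollary \ref{irr}), for which the conjecture proposes no formula. Such an isomorphism is in the spirit of the relative Langlands duality of \cite{bzsv}; Shtotland (\cite{sht}) has obtained an analogue for the Iwahori-fixed functions on $GL_{2n}/Sp_{2n}$.

For the proof, we filter the left-hand side by the Borel orbits on $X$, and the right-hand side by the Borel orbits on the variety of extensions of $\lambda$. The graded pieces correspond to each other as in Vogan's duality for real groups, and we borrow from \cite{av} the use of Tits representatives as base points. Each piece carries an intertwining period, in the sense of \cite{lr} and \cite{cm}. After normalization by gamma factors, these periods are permuted by the Weyl group with no scalar factor (theorem \ref{fe}). For the open orbits and $\bH=U_n$, that idea is in \cite{flo}; see also \cite{sak}. The absence of scalars is what controls the groups $\pi_0(S_\phi)$. We then embed both modules in a common localization, and show that they have the same image.

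We do not treat the other Bernstein components, nor the groups which remain nonsplit over $E$.

Section 2 contains the notations. Section 3 describes the algebra $\cA$ and section 4 the two sets of orbits. The periods are studied in section 5. Theorem \ref{th2} is proved in section 6, and the multiplicities are computed in section 7.

\section{Notations}

We write $z\mapsto\bar z$ for the conjugation of $E/F$, and $|.|_E$, $|.|_F$ for the normalized absolute values. Let $\eta$ be the quadratic character of $F^\times$ attached to $E$; fix $\epsilon\in F^\times$ with $\eta(\epsilon)=-1$. The relative Weil group is $W_{E/F}=E^\times\sqcup E^\times\jmath$, with $\jmath z\jmath^{-1}=\bar z$ and $\jmath^2=\epsilon$. Its characters are those of $F^\times$, through $z\mapsto z\bar z$, $\jmath\mapsto\epsilon$.

Fix a nontrivial character $\psi_F$ of $F$, set $\psi_E=\psi_F\circ\mathrm{tr}_{E/F}$, and use self-dual measures. For $k=E$ or $F$, let $\gamma_k(\chi)=\int_k\chi^{-1}(z)\psi_k(z)dz$ be Tate's factor $\gamma(0,\chi,\psi_k)$. It has a simple zero at $\chi=1$, a simple pole at $\chi=|.|_k$, and no other zero or pole.

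Fix a Borel pair of $\bH$ over $F$, with groups of $E$-points $B=TU$ and $T$. Let $\delta$ be the modulus character of $B$, $W$ the Weyl group and $L$ the cocharacter lattice; conjugation acts on $T=L\otimes E^\times$ through the second factor. For a character $\mu$ of $T$ and a root $\beta$, set $\mu_\beta=\mu\circ\beta^\vee$, and let $I(\mu)$ be the normalized induced representation.

A pinning gives, for each simple root $\alpha$, a morphism $SL_2(E)\to G$; let $u_\alpha(b)$ and $n_\alpha$ be the images of $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Rescaling an $F$-pinning by a nonzero element of trace zero, we assume:
\[\sigma(u_\alpha(b))=u_{\sigma\alpha}(-\bar b).\]
Let $n_w$ be the Tits representative of $w\in W$. We denote by $U_\alpha$ the root subgroup, and by $P_\alpha=M_\alpha U^\alpha$ the standard parabolic subgroup attached to $\alpha$.

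If $\varpi$ is a form of top degree on a smooth $E$-variety, $|\varpi|_E^{1/2}$ is a measure on the points of each of its $F$-forms. We use these measures on the $F$-forms of $E^2$, of $SL_2$ and of products of root subgroups, $\varpi$ being given by the Chevalley coordinates.

Let $(\hG,\hat B,\hT)$ be the dual group, with its pinning $(Z_\alpha)$ and its Tits representatives $\hat n_w$. Let $\gt=\mathrm{Lie}(\hT)$, let $\gu$ be the nilradical of $\mathrm{Lie}(\hat B)$, and write $\hat\beta$ for $\beta^\vee$ viewed as a root of $\hG$. Let $\vartheta$ be the involution of $(\hG,\hat B,\hT)$ which acts on $L$ by $-w_{long}\sigma$ and sends $Z_\alpha$ to $-Z_{\vartheta\alpha}$. Our $L$-group is $\hG\rtimes\langle\vartheta\rangle$. Sending $Z_\alpha$ to $+Z_{\vartheta\alpha}$ instead gives the $L$-group of $\bH^{op}$.

A character $\lambda$ of $T$ is the same as a morphism $E^\times\to\hT$; let $\hG_\lambda$ and $\hat B_\lambda$ be its centralizers in $\hG$ and $\hat B$. Set:
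\begin{align*}
V_\lambda&=\{N\in\mathrm{Lie}(\hG)\mid\Ad(\lambda(z))N=|z|_EN\text{ for all }z\},\\
Y_\lambda&=\{y\in\hG\vartheta\mid y^2=\lambda(\epsilon),\ y\lambda(z)y^{-1}=\lambda(\bar z)\text{ for all }z\},\\
V_{\lambda,y}&=\{N\in V_\lambda\mid\Ad(y)N=|\epsilon|_FN\}.
\end{align*}
An element $y\in Y_\lambda$ is an extension of $\lambda$ to $W_{E/F}$, by $\jmath\mapsto y$. We fix $\lambda$ and write $\Lambda=W\lambda$, $V=V_\lambda$, $Y=Y_\lambda$ and:
\[\mathcal Y=\{(y,N)\in Y\times V\mid N\in V_{\lambda,y}\}.\]
For a Weil--Deligne parameter $\Phi=(\lambda,N)$, the fiber $Y_\Phi$ of $p:\mathcal Y\to V$ at $N$ is the variety of extensions of $\Phi$. It is a finite union of open orbits $S_\Phi/S_\phi$.

Sheaves on $V$ are $\hG_\lambda$-equivariant, with complex coefficients, and $e(\cdot)$ denotes an equivariant Euler class. Equivariant (co)homology groups and $\Ext^*$ groups of sheaves are completed with respect to the degree. By {\em generic} we mean outside a nowhere dense Zariski closed subset.

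\section{The Hecke algebra of the principal series}

The results of this section are known; we recall them to fix the normalizations.

\subsection{The Springer complex}

Let $\cB$ be the variety of Borel subgroups of $\hG$ containing the image of $\lambda$, and $\tilde V$ that of pairs $(N,B')\in V\times\cB$ with $N\in\mathrm{Lie}(B')$. Let $\cL$ be the direct image on $V$ of the constant sheaf of $\tilde V$, and $\cB_\Phi$ the fiber of $\tilde V$ over $\Phi$. The $\hG_\lambda$-orbits on $\cB$ are, up to conjugation, the $\hG_\mu/\hat B_\mu$, $\mu\in\Lambda$. Hence:
\[H^*_{\hG_\lambda}(\tilde V)=R=\prod_{\mu\in\Lambda}R_\mu,\qquad R_\mu=\C[[\gt]].\]
For a simple root $\alpha$, define $\tau_\alpha\in\mathrm{Frac}(R)\rtimes W$ as follows, $1_\mu$ being the unit of $R_\mu$:
\[1_\mu\tau_\alpha=\begin{cases}1_\mu\hat\alpha^{-1}(1-s_\alpha)&\text{if }\mu_\alpha=1,\\1_\mu\hat\alpha s_\alpha&\text{if }\mu_\alpha=|.|_E,\\1_\mu s_\alpha&\text{otherwise.}\end{cases}\]
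Let $\cA$ be the algebra generated by $R$ and the $\tau_\alpha$. Set $D=e(V)\in R^W$; its $\mu$-component is the product of the $\hat\beta$ such that $\mu_\beta=|.|_E$. The algebra $\cA[D^{-1}]$ contains $R\rtimes W$.

\begin{prop}\label{geo}
\begin{enumerate}
\item We have $\Ext^*(\cL,\cL)=\cA$. After inverting $D$, its action on $H^*_{\hG_\lambda}(Y\times\tilde V)=\bigoplus_\mu H^*_{\hT}(Y_\mu)$ extends the natural action of $R\rtimes W$, where $W$ acts through the normalizer of $\hT$.
\item The varieties $\cB_\Phi$ have no odd cohomology.
\item A simple perverse sheaf on $V$ which is not a shifted summand of $\cL$ has no nonzero morphism, of any degree, to or from $\cL$.
\end{enumerate}
\end{prop}

The first assertion is the usual computation of the convolution algebra (see \cite[chapter 8]{cg} and \cite{sau}). That algebra has an $R$-basis of fundamental classes indexed by relative positions, and is generated by $R$ and the classes of the simple reflections. Such a class acts by push-pull along a $\mathbb P^1$-bundle when $\mu_\alpha=1$. Otherwise it acts by $s_\alpha$, multiplied by $\hat\alpha$ when it is the direct image from a subbundle of corank one.

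The roots with $\lambda_\beta\in|.|_E^{\mathbb Z}$ define a $\mathbb Z$-graded reductive Lie algebra whose components of degrees $0$ and $1$ are $\mathrm{Lie}(\hG_\lambda)$ and $V$. Assertion (2) is then \cite[theorem 4.1]{kl}, and for $\hG_\lambda^\circ$, (3) is the orthogonality of distinct cuspidal supports (\cite{lu}; see also \cite{sol2}). The case of $\hG_\lambda$ follows, because $\cL$ is induced from $\hG_\lambda^\circ$. $\Box$

An enhanced parameter $(\Phi,\rho)$ defines a simple perverse sheaf $IC_{\Phi,\rho}$ on $V$. We call it {\em principal} if that sheaf is a shifted summand of $\cL$. The multiplicity spaces of these summands are the simple $\cA$-modules (\cite[8.6]{cg}), and the one indexed by $(\Phi,\rho)$ is a submodule of $\Hom_{\pi_0(S_\Phi)}(\rho,H^*(\cB_\Phi))$. The two modules are equal when the orbit of $N$ is open.

\subsection{The Jacquet functor}

Let $\cR$ be the ring of regular functions on the variety of unramified twists of the elements of $\Lambda$. Its completion at $\Lambda$ is $R$, with the coordinates $\zeta\mapsto\mu|.|_E^\zeta$, $\zeta\in\gt$. Let $r(\pi)$ be the part of the normalized Jacquet module of $\pi$ lying over that variety, and set $r_\Lambda(\pi)=R\otimes_{\cR}r(\pi)$. A {\em form of weight $\mu$} on $\pi$ is a $(B,\mu\delta^{1/2})$-equivariant linear form; we also view it as a $G$-map $\pi\to I(\mu)$.

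Let $\alpha$ be simple, $\varphi\in I(\mu)$ and $g\in G$. The function $h\mapsto\varphi(hg)$ on $SL_2(E)$ depends only on the bottom row $u=(0,1)h$, and is homogeneous of degree $\mu_\alpha^{-1}|.|_E^{-1}$. If $\mu_\alpha\neq|.|_E$, it extends uniquely to a homogeneous distribution on $E^2$. The Fourier transform $\cF$ with kernel $\psi_E(u'\wedge u)$ thus defines an operator $\cF_\alpha:I(\mu)\to I(s_\alpha\mu)$. Integrating in polar coordinates, we find:
\begin{equation}\label{gg}
\cF_\alpha=\gamma_E(\mu_\alpha)M(s_\alpha),\qquad M(s_\alpha)\varphi(g)=\int_E\varphi(n_\alpha^{-1}u_\alpha(b)g)db.
\end{equation}
These are the Gelfand--Graev operators. They are involutions, and satisfy the braid relations by (\ref{gg}). When $\mu_\alpha=1$ we have $\cF_\alpha=1$, since our function is then a superposition of Haar measures of $E$-lines.

\begin{prop}\label{hecke}
The functor $r_\Lambda$ takes values in $\cA$-modules, in such a way that $\ell\circ s_\alpha=\cF_\alpha\circ\ell$ for every form $\ell$ at whose weight $\cF_\alpha$ is defined. It is an equivalence from the representations $\pi$ of finite length with cuspidal support $\Lambda$ to the finite-dimensional $\cA$-modules. For such a $\pi$ and any smooth $\pi'$, we have $\Ext^i_G(\pi',\pi)=\Ext^i_{\cA}(r_\Lambda(\pi'),r_\Lambda(\pi))$.
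\end{prop}

We have $r(\pi)=\mathcal P\otimes_G\pi$, where $\mathcal P$ is the module of regular sections of the family $I(\mu^{-1})$. By Bernstein's theorems (\cite[chapter VI]{ren}), $\mathcal P$ is a finitely generated projective generator of its block. It is therefore enough to identify the completion of $\mathcal E=\mathrm{End}_G(\mathcal P)$ with $\cA$, letting $s_\alpha$ act by the transpose of $\cF_\alpha$.

By Frobenius reciprocity and the geometric lemma, $\mathcal E$ has a filtration indexed by $W$, whose $w$-th quotient is free of rank one over $\cR$. An element generates that quotient if it equals the transposed standard operator ${}^tM(w)$ up to shorter terms with rational coefficients. Now $1_\mu{}^tM(s_\alpha)$ is regular when $\mu_\alpha\neq1$, and $1_\mu\gamma_E(\mu_\alpha)^{-1}(s_\alpha-1)$ is regular when $\mu_\alpha=1$. By (\ref{gg}), these are the $1_\mu\tau_\alpha$ up to units. Since standard operators multiply along reduced words, the corresponding products of the $\tau_\alpha$ form an $R$-basis of the completion. $\Box$

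We let $\pi(\Phi,\rho)\subset\nabla(\Phi,\rho)$ be the representations attached to the two modules of subsection 3.1. This is the Kazhdan--Lusztig parametrization, extended to the principal series (\cite{kl}, \cite{ree}, \cite{sol}). The $\nabla(\Phi,\rho)^\vee$ are the standard representations, and the generic packets, which include the tempered ones, are those where the orbit of $N$ is open.

The $\cF_\alpha$ preserve the Jacquet integrals defined by $\psi_E$ and our pinning. The parametrization is therefore normalized by a Whittaker character trivial on $U\cap\bH(F)$, and every such character arises from a suitable pinning.

\section{The Borel orbits and their duals}

Let $\cI$ be the set of involutions in $W\sigma$, acting on $L$. For $w\in\cI$, let $\Sigma_w=\{\beta>0\mid w\beta<0\}$ and $l(w)=\#\Sigma_w$, and let $\gt_w$ be the $(-1)$-eigenspace of $w$ in $\gt$. Write $w=w'\sigma$ and $-w=w''\vartheta$ with $w',w''\in W$, and set:
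\[x_w=n_{w'}\sigma,\qquad y_w=\hat n_{w''}\vartheta,\qquad T_w=\{a\in T\mid a\,w(\bar a)=1\}.\]

\begin{lemme}\label{tits}
We have $x_w^2=1$ and $y_w^2=1$. Let $\alpha$ be simple and $s=s_\alpha$.
\begin{enumerate}
\item If $w\alpha>0$ and $w\alpha\neq\alpha$, then $x_{sws}=n_\alpha x_wn_\alpha^{-1}$ and $y_w=\hat n_\alpha y_{sws}\hat n_\alpha^{-1}$.
\item If $w\alpha=\alpha$, then $x_{sw}=n_\alpha x_w$ and $y_w=\hat n_\alpha y_{sw}$. Moreover $x_w$ sends $u_\alpha(b)$ to $u_\alpha(-\bar b)$, and $y_{sw}$ sends $Z_\alpha$ to $-Z_\alpha$.
\end{enumerate}
\end{lemme}

We have $\sigma(n_\alpha)=n_{\sigma\alpha}^{-1}$. Since $\sigma(w')=w'^{-1}$, this gives $\sigma(n_{w'})=n_{w'}^{-1}$. The product formulas hold because lengths add. Finally, a Tits representative which sends a simple root to a simple root respects their pinnings (\cite[9.3.5]{spr}). The same arguments apply to $\vartheta$ and $-w$. $\Box$

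\begin{lemme}\label{length}
If $w,w'\in\cI$ are distinct and $\gt_w\subset\gt_{w'}$, then $l(w')>l(w)$.
\end{lemme}

The element $ww'$ of $W$ fixes $\gt_w$ pointwise, hence lies in the group $W'$ generated by the reflections in the roots fixed by $w$. An element of minimal length in $wW'$ sends the positive ones among these roots to positive roots. Only one element of the coset does so, and $w$ does. $\Box$

Let $X_w=X\cap Bx_wB$, and let $X_{\leq w}$ be the intersection of $X$ with the closure of $Bx_wB$. Set $U_w=U\cap x_wUx_w^{-1}$.

\begin{prop}\label{orb}
The $X_w$, $w\in\cI$, partition $X$. Every $U$-orbit in $X_w$ contains exactly one element $x=ax_w$ with $a\in T_w$. Its stabilizer $U^x$ is an $F$-form of $U_w$.
\end{prop}

Write an element of $X$ as $uxu'$, with $u,u'\in U$ and $x$ normalizing $T$. Uniqueness in the Bruhat decomposition gives $x^2=1$, hence $x=ax_w$ with $a\in T_w$. After conjugation we may take $u'=1$, and $u$ is then a cocycle in $U_w$ for the Galois action defined by $x$. By the additive form of Hilbert 90 it is a coboundary. $\Box$

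Let $\cV_w$ be the complex algebraic group of characters of $T_w$, whose Lie algebra is $\gt_w$, and let $\cV=\bigsqcup_w\cV_w$. For $v\in\cV_w$, set $l(v)=l(w)$ and:
\[\mu_v(t)=v(t\,w(\bar t)^{-1}).\]
Choose $\tau\in\hT$ such that $\xi(\tau)=v(\xi(\epsilon))$ for every $\xi\in L$ with $w\xi=-\xi$, and set $y_v=\tau y_w$.

The map $v\mapsto(\mu_v,y_v)$ is a bijection from $\cV$ to the set of $\hT$-conjugacy classes of pairs $(\mu,y)$ such that $y\in Y_\mu$ normalizes $\hT$. This is the Langlands correspondence for the tori $T_w$. It can be checked directly on their indecomposable factors, which are $F^\times$, $E^\times$ and the norm one group. Conjugation by the normalizer of $\hT$ now defines an action of $W$ on $\cV$.

\begin{prop}\label{dual}
Let $v\in\cV_w$, let $\alpha$ be simple and $s=s_\alpha$.
\begin{enumerate}
\item If $w\alpha\neq-\alpha$, then $sv=v\circ s$.
\item If $w\alpha=-\alpha$, then $sv=(v\circ s)(\eta\circ\alpha)$. Set $\chi_v=v\circ\alpha^\vee|_{F^\times}$; then $W_{E/F}$ acts on $Z_\alpha$, through $(\mu_v,y_v)$, by $\eta\chi_v$.
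\item If $w\alpha=-\alpha$ and $\chi_v=1$, let $c(v)\in\cV_{sw}$ correspond to $(\mu_v,\tau y_{sw})$. Then $y_v$ and $y_{c(v)}$ are conjugate under the root $SL_2$ of $\hat\alpha$, which lies in $\hG_{\mu_v}$. Every $v'\in\cV_{sw}$ with $(\mu_{v'})_\alpha=1$ is of the form $c(v)$.
\end{enumerate}
\end{prop}

If $w\alpha\neq\pm\alpha$, use lemma \ref{tits}(1). Otherwise, by lemma \ref{tits}(2), $y_w$ inverts $\hat n_\alpha$, hence $\hat n_\alpha y_w\hat n_\alpha^{-1}=\hat n_\alpha^2y_w$. The factor $\hat n_\alpha^2$ multiplies $\xi(\tau)$ by $(-1)^{\langle\alpha,\xi\rangle}$. This is $1$ if $w\alpha=\alpha$, and $\eta(\alpha(\xi(\epsilon)))$ if $w\alpha=-\alpha$. In the latter case $y_v$ acts on $Z_\alpha$ by $-\chi_v(\epsilon)$. This proves (1) and (2).

In (3), $\tau$ and $\mu_v$ centralize the root $SL_2$. The square root of $\hat n_\alpha$ in its rotation subgroup is inverted by $y_w$, so it conjugates $y_w$ to $\hat n_\alpha y_w=y_{sw}$. Given $v'$, we can choose its $\tau$ in the kernel of $\hat\alpha$, whence the last assertion. $\Box$

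\section{The periods}

\subsection{Definition}

For $f\in\cS(X)$, $a\in T_w$ and $x=ax_w$, set:
\[\Omega_wf(a)=\delta(a)^{-1/4}\int_{U/U^x}f(uxu^{-1})du.\]
The integral converges because unipotent orbits on an affine variety are closed. Conjugation by $t\in T$ multiplies $a$ by $t\,w(\bar t)^{-1}$, and multiplies the measure by $\delta(t)\delta(t\,w(\bar t))^{-1/4}$. Hence:
\[\Omega_w(tf)(t\,w(\bar t)^{-1}a)=\delta(t)^{1/2}\Omega_wf(a).\]
Since $X_w$ is a finite union of open $B$-orbits, $\Omega_w$ identifies the normalized Jacquet module of $\cS(X_w)$ with $\cS(T_w)$. Its support is the set of the $\mu_v$, $v\in\cV_w$. Lemma \ref{length} therefore gives:

\begin{lemme}\label{kill}
Let $C$ be a closed union of sets $X_{w'}$ with $w'\neq w$ and $l(w')\leq l(w)$. For each component of $\cV_w$, there exists a regular function $q$ on the characters of $T$ which kills the Jacquet module of $\cS(C)$, and such that $q(\mu_v)$ is not identically zero on that component. In particular, for generic $v\in\cV_w$, $\cS(C)$ has no nonzero form of weight $\mu_v$.
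\end{lemme}

Give volume $1$ to the maximal compact subgroup of $T_w$. If the restriction of $f$ to $X_{\leq w}$ is supported in $X_w$, set:
\[J_v(f)=\int_{T_w}\Omega_wf(a)v(a)da.\]
For arbitrary $f$, apply the lemma to $C=X_{\leq w}-X_w$ and set $J_v(f)=q(\mu_v)^{-1}J_v(qf)$, where $qf$ is computed in the Jacquet module. Then $J_v$ is a form of weight $\mu_v$, supported on $X_{\leq w}$, which is rational in $v$.

\subsection{Three computations in rank one}

Fix a simple root $\alpha$ and set $s=s_\alpha$. Let $C_0>0$ be such that the measure $|db\wedge db'|_E^{1/2}$ on $\{(b,\bar b)\}\subset E^2$ is $C_0^{-1}db$.

\begin{lemme}\label{cx}
Assume $w\alpha>0$ and $w\alpha\neq\alpha$. For generic $v\in\cV_w$, we have $M(s)J_v=C_0J_{sv}$.
\end{lemme}

Set $w'=sws$. Both sides are supported on the $P_\alpha$-stable set $X_{\leq w'}$. By lemma \ref{kill}, it is enough to test them on functions $f$ whose restriction to that set is supported in $X_{w'}$. All the integrals then have compact support.

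Let $x=ax_w$. The group $U_w$ is an extension of $U_\alpha\times U_{w\alpha}$ by $U'=n_\alpha^{-1}U_{w'}n_\alpha$. The image of $U^x$ in the quotient is $\{(b,c\bar b)\}$ for some $c$ with $|c|_E=|\alpha(a)|_E^{-1}$. Thus $U/U^x=U^\alpha/U'^x$, and the measure on the first space is $C_0|\alpha(a)|_E^{1/2}$ times the measure on the second. Since $\delta(s(a))=\delta(a)|\alpha(a)|_E^{-2}$ and $n_\alpha xn_\alpha^{-1}=s(a)x_{w'}$, we obtain:
\[\int_E\Omega_w(n_\alpha^{-1}u_\alpha(b)f)(a)db=C_0\,\Omega_{w'}f(s(a)).\]
We integrate against $v$ and use proposition \ref{dual}(1). $\Box$

For the rest of this subsection, assume $w\alpha=\alpha$, and set $w_1=sw$ and $X_\alpha=X\cap M_\alpha x_w$. As in proposition \ref{orb}, the set $X_w\cup X_{w_1}=X\cap P_\alpha x_wP_\alpha$ fibers over $X_\alpha$, and the fibers are the $U^\alpha$-orbits.

Call $f$ {\em good} if its restriction to $X_{\leq w_1}$ is supported in $X_w\cup X_{w_1}$. Let $f'(mx_w)$ then be its integral over the fiber of $mx_w$, multiplied by $\delta_{P_\alpha}(m)^{-1/4}$. The map $f\mapsto f'$ is onto $\cS(X_\alpha)$ and commutes with $SL_2(E)$. We have:
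\begin{align*}
\Omega_wf(a)&=\int_{U_\alpha/U_\alpha^x}f'(uxu^{-1})du,&x&=ax_w,\\
\Omega_{w_1}f(a)&=|\alpha(a)|_F^{-1/2}\int_{U_\alpha}f'(uxu^{-1})du,&x&=ax_{w_1}.
\end{align*}
The other strata of $X_{\leq w_1}$ have length at most $l(w)$. By lemma \ref{kill}, the two functional equations below need only be tested on good functions.

\begin{lemme}\label{cl}
For generic $v\in\cV_w$, we have $\cF_\alpha J_v=J_{sv}$.
\end{lemme}

Let $x=ax_w$ and $c=\alpha(a)$; then $c\bar c=1$. By lemma \ref{tits}, $x$ acts on $S=SL_2(E)$ by $h\mapsto k\bar hk^{-1}$, with $k=\mathrm{diag}(-c,1)$. The bottom rows of the elements of the fixed group $S^x$ are the nonzero vectors of the $F$-form
\[L_a=\{u\in E^2\mid\bar u_1=-cu_1,\ \bar u_2=u_2\}.\]
Set $\varphi_a((0,1)h)=\Omega_w(hf)(a)$. Unfolding, we find for $\Psi\in\cS(E^2)$:
\begin{equation}\label{unf}
\int_{E^2}\varphi_a\Psi=\int_{S^x\backslash S}f'(h^{-1}xh)\Big(\int_{L_ah}\Psi\Big)dh.
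\end{equation}
The Fourier transform of the measure of an $F$-form of $E^2$ is a positive multiple of the measure of its orthogonal. The multiple does not depend on the form, since $GL_2(E)$ permutes the forms transitively, and it is $1$ because $\cF^2=1$.

Here $L_a^\perp=\{u\mid\bar u_1=-u_1,\ \bar u_2=c^{-1}u_2\}$. Write $c=z/\bar z$ and $g=\mathrm{diag}(z^{-1},z)$. Then $gxg^{-1}=s(a)x_w$ and $L_a^\perp g^{-1}=L_{s(a)}$. The substitution $h\mapsto gh$ in (\ref{unf}) gives $\cF\varphi_a=\varphi_{s(a)}$. These functions vanish for $a$ outside a compact set; we integrate against $v$ and use proposition \ref{dual}(1). $\Box$

\begin{lemme}\label{op}
For $v\in\cV_{w_1}$, set $J_v^*=\gamma_F(\chi_v^{-1})J_v$.
\begin{enumerate}
\item For generic $v$, we have $\cF_\alpha J_v^*=J_{sv}^*$.
\item If $f$ is good, $J_v^*(f)$ is regular outside the locus $\chi_v=|.|_F^{-1}$.
\item On the locus $\chi_v=1$, and on good functions, $J_v^*$ is $J_{c(v)}$ multiplied by a regular function of $v$ which vanishes nowhere.
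\end{enumerate}
\end{lemme}

Let $x=ax_{w_1}$; now $c=\alpha(a)$ lies in $F^\times$. Over $E$, the open cell of $X_\alpha$ becomes the big Bruhat cell of $M_\alpha$, so $|c|_F^{-1}du\,da$ is the restriction of an invariant measure $dx$. Therefore:
\[J_v(f)=\int_{X_\alpha}f'(x)\kappa_v(x)dx,\qquad\kappa_v(uax_{w_1}u^{-1})=v(a)|c|_F^{1/2},\]
for generic $v$ in the domain of convergence.

The element $x$ acts on $SL_2(E)$ by $h\mapsto k\bar hk^{-1}$, with $k=\left(\begin{smallmatrix}0&c\\1&0\end{smallmatrix}\right)$. If $h$ has bottom row $u$, the lower right entry of $hk\bar h^{-1}k^{-1}$ is $Q_c(u)=u_2\bar u_2-cu_1\bar u_1$. Hence $hxh^{-1}$ is $U_\alpha$-conjugate to $\alpha^\vee(Q_c(u))^{-1}x$ when $Q_c(u)\neq0$. Writing $\chi=\chi_v$, we get:
\begin{gather*}
\gamma_F(\chi^{-1})\kappa_v(hxh^{-1})=v(a)|c|_F^{1/2}K_\chi(u),\\
K_\chi=\gamma_F(\chi^{-1})\chi^{-1}(Q_c)|Q_c|_F^{-1}=\int_F\chi(t)\psi_F(tQ_c)dt.
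\end{gather*}
In particular the integral for $J_v(f)$ converges when $\mathrm{Re}\,\chi<0$. The last integral converges as a distribution on $E^2$ when $|\mathrm{Re}\,\chi|<1$.

The form $Q_c$ is the norm form of a quaternion algebra, with Weil index $\eta(c)$. By Weil's formula (\cite{weil}):
\[\cF(\psi_F(tQ_c))=\eta(c)|c|_F^{-1}|t|_F^{-2}\psi_F(Q_c/ct).\]
Substituting $t\mapsto1/ct$, we obtain $\cF K_\chi=\eta(c)\chi(c)^{-1}K_{\chi^{-1}}$. By proposition \ref{dual}(2), $v(a)\eta(c)\chi(c)^{-1}=(sv)(a)$ and $\chi_{sv}=\chi^{-1}$. Every element of $X_\alpha$ is $SL_2(E)$-conjugate to some $ax_{w_1}$, so (1) follows by integration against $f'$.

The map $Q_c$ is submersive on $E^2-\{0\}$. Hence the only pole of $\chi^{-1}(Q_c)|Q_c|_F^{-1}$ there is a simple one at $\chi=1$, which proves (2).

At $\chi=1$, $K_\chi$ is the Dirac measure of the cone $Q_c=0$, which is nonzero for $c=1$. Thus $J_v^*(f)$ is a nonzero linear form in $\Omega_wf$, of weight $\mu_v$. If $\xi\in L$ and $w\xi=-\xi$, then $\xi(\epsilon)$ is central in $M_\alpha$ and acts on $X_\alpha$ by translation, multiplying $\kappa_v$ by $v(\xi(\epsilon))$. These elements and the $t\,w(\bar t)^{-1}$ generate $T_w$. Our linear form is therefore a multiple of integration against $c(v)$, which proves (3). $\Box$

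\subsection{The normalized periods}

Let $v\in\cV_w$ and $\mu=\mu_v$. The group $W_{E/F}$ acts through $(\mu,y_v)$ on $\gu_v=\gu\cap\Ad(y_v)\gu$, which is the sum of the root spaces indexed by $\Sigma_w$. When $w\beta=-\beta$, let $\xi_\beta$ be the character by which it acts on the root space of $\hat\beta$. Set:
\[\gamma_v=\prod_{\substack{\beta\in\Sigma_w\\w\beta=-\beta}}\gamma_F(\eta\xi_\beta^{-1})\prod_{\substack{\{\beta,-w\beta\}\subset\Sigma_w\\w\beta\neq-\beta}}C_0\gamma_E(\mu_\beta^{-1}),\qquad j_v=\gamma_vJ_v.\]
The second product is well defined, because $\mu_\beta$ and $\mu_{-w\beta}$ are Galois conjugate. No $\hat\beta$ with $\beta\in\Sigma_w$ vanishes on $\gt_w$, so $\gamma_v$ is a nonzero rational function on each component of $\cV_w$.

\begin{theo}\label{fe}
For every simple root $\alpha$ and generic $v\in\cV$, we have $\cF_\alpha j_v=j_{s_\alpha v}$.
\end{theo}

The parameter of $sv$ is conjugate to that of $v$. Hence the factor attached to $\beta$ for $v$ equals the factor attached to $s\beta$ for $sv$.

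If $w\alpha=\pm\alpha$, then $s$ permutes $\Sigma_w-\{\alpha\}$, and we conclude by lemma \ref{cl}, or by lemma \ref{op}(1) and the equality $\eta\xi_\alpha^{-1}=\chi_v^{-1}$.

Otherwise, since $\cF_\alpha^2=1$, we may assume $w\alpha>0$. Then $\Sigma_{sws}$ is the union of $s\Sigma_w$ and of the pair containing $\alpha$, so $\gamma_{sv}=C_0\gamma_E(\mu_\alpha)\gamma_v$. We conclude by (\ref{gg}) and lemma \ref{cx}. $\Box$

\section{The module $\cS(X)$}

In this section we prove theorem \ref{th2}. Set:
\[\cM=r_\Lambda(\cS(X)),\qquad\cM'=\Ext^*(\cK,\cL),\qquad\cN=\bigoplus_{\mu\in\Lambda}H^*_{\hT}(Y_\mu)[D^{-1}].\]

\subsection{Adapted maps}

Let $\cV_\Lambda$ be the finite set of the $v\in\cV$ with $\mu_v\in\Lambda$. For $v\in\cV_\Lambda\cap\cV_w$, the completed local ring of $\cV$ at $v$ is $R_v=\C[[\gt_w]]$. It is a quotient of $R_{\mu_v}$; let $I_v$ be the kernel of $R\to R_v$.

Write $|\mu_v|=|.|_E^\nu$, with $\nu\in\gt$ real. The following observation is essential:
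\begin{equation}\label{nu}
\nu\in\gt_w,\quad\text{and}\quad\hat\beta(\nu)=1\ \text{ if }(\mu_v)_\beta=|.|_E.
\end{equation}
In particular $D$ is nonzero in $R_v$.

Write $\gu_v[\xi]$ for the $\xi$-eigenspace of $W_{E/F}$ in $\gu_v$, and set:
\[e_v=e(\gu_v[\eta])/e(\gu_v[\eta|.|_F^{-1}])\in R_v[D^{-1}].\]
Inspecting the zeros and poles of its factors, we see that the germ of $\gamma_v$ is $e_v$ multiplied by a unit of $R_v$.

The proof of proposition \ref{orb}, applied to the $\hG_\mu^\circ$-cosets meeting $Y_\mu$, shows that the $\hat B_\mu$-orbits on $Y_\mu$ are the orbits $O_v$ of the $y_v$ with $\mu_v=\mu$. The union of those with $l(v)\geq k$ is closed, and the orbits with a given $l(v)$ are open in their union. We have $H^*_{\hT}(O_v)=R_v$, and the conormal space of $O_v$ at $y_v$ is $\gu_v[\eta]$.

For $n\in\cN$, let $n_v\in R_v[D^{-1}]$ be its restriction to $O_v$. Let $\cN^{\geq k}$ be the set of $n$ such that $n_v=0$ whenever $l(v)<k$. The strata have even cohomology and nonzero normal Euler classes, so the Gysin sequences give:
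\begin{equation}\label{ab}
\cN^{\geq k}=0\ \text{ for large }k,\qquad n_v\in e_vR_v[D^{-1}]\ \text{ for }n\in\cN^{\geq l(v)}.
\end{equation}

Let $Q$ be an $R$-module with a finite decreasing filtration whose $k$-th quotient is $\bigoplus_{l(v)=k}R_v$. We say that an $R$-linear map $i:Q\to\cN$ is {\em adapted} if $i(Q^{\geq k})\subset\cN^{\geq k}$ for all $k$, and if there exist units $u_v\in R_v^\times$ such that:
\[i(m)_v=u_ve_vm_v\quad\text{for }m\in Q^{\geq l(v)},\]
where $m_v$ is the $v$-component of the class of $m$.

\begin{prop}\label{rigid}
Adapted maps are injective, and they all have the same image.
\end{prop}

Injectivity is clear, and so is the equality $i(Q)\cap\cN^{\geq k}=i(Q^{\geq k})$. Let $i':Q'\to\cN$ be another adapted map. We prove $i(Q^{\geq k})=i'(Q'^{\geq k})$ by descending induction on $k$.

Let $v\in\cV_w$ with $l(v)=k$, and let $m\in Q^{\geq k}$ have its class in $R_v$. Choose $m'\in Q'^{\geq k}$, with class in $R_v$, such that $n=i(m)-i'(m')$ lies in $\cN^{\geq k+1}$. By the induction hypothesis, $I_vn\subset i(Q)$. It is enough to prove $n\in i(Q)$.

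Assume the contrary. Subtracting an element of $i(Q^{\geq k+1})$, we find $v'\in\cV_{w'}$ such that $l(v')>k$, $n\in\cN^{\geq l(v')}$ and $n_{v'}\notin e_{v'}R_{v'}$. By (\ref{ab}), $n_{v'}/e_{v'}$ has a pole along some factor $\hat\beta$ of $D$. Multiplication by $I_v$ removes that pole. Hence $\mu_{v'}=\mu_v$ and $\gt_{w'}\cap\ker\hat\beta\subset\gt_w$.

By (\ref{nu}), $\gt_{w'}$ is spanned by that hyperplane and by $\nu$, which also lies in $\gt_w$. Thus $\gt_{w'}\subset\gt_w$. Since $l(w')>l(w)$, this contradicts lemma \ref{length}. $\Box$

\subsection{The dual side}

\begin{prop}\label{emb1}
There exists an adapted $\cA$-linear map $\cM'\to\cN$.
\end{prop}

The module $\cM'$ is the equivariant Borel--Moore homology of $\mathcal Y\times_V\tilde V$. Its $\mu$-component is the $\hT$-equivariant homology of the variety of pairs $(y,N)$ with $y\in Y_\mu$ and $N\in V_{\mu,y}\cap\gu$. Over $O_v$ this variety is a vector bundle. This gives the filtration, with graded pieces generated by fundamental classes.

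Take the direct image into $Y\times\tilde V$, and divide it by the Euler class of the bundle $V/V_{\lambda,y}$ on $Y$. That class divides $D$, and multiplication by it commutes with $\cA$. We obtain an $\cA$-linear filtered map to $\cN$.

Take $y=y_v$. The $v$-component of the image of the fundamental class is:
\[e(\gu_v[\eta])\,\frac{e((V_\mu\cap\gu)/(V_{\mu,y}\cap\gu))}{e(V_\mu/V_{\mu,y})}=\frac{e(\gu_v[\eta])}{e(V_\mu/(V_{\mu,y}+V_\mu\cap\gu))},\]
up to sign. The Killing form identifies the dual of the last quotient with $\gu_v[\eta|.|_F^{-1}]$, so this is $\pm e_v$. $\Box$

\subsection{The $p$-adic side}

We filter $\cM$ by the open sets $\bigcup_{l(w)\geq k}X_w$. By subsection 5.1, the $k$-th quotient is $\bigoplus_{l(v)=k}R_v$. The germs of the normalized periods are $R$-linear maps $j_v:\cM[D^{-1}]\to\mathrm{Frac}(R_v)$. By theorem \ref{fe} and proposition \ref{hecke}, the family $(j_v)_{v\in\cV_\Lambda}$ is $W$-equivariant.

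\begin{lemme}\label{reg}
The map $j_v$ takes values in $R_v[D^{-1}]$.
\end{lemme}

Let $v\in\cV_w$, and consider a prime divisor of $R_v$ on which $D$ does not vanish. The factor $\gamma_v$ is regular along it. By its definition, so is $J_v$, unless the divisor is a hyperplane $\gd=\gt_w\cap\gt_{w'}$ with $l(w')<l(w)$.

Choose generic real vectors $\zeta_1\in\gd$, $\zeta_2\in\ker(w-1)$ and $\zeta_3\in\gt$. By equivariance we may assume that $\zeta_1+t\zeta_2+t^2\zeta_3$ is dominant for small $t>0$. Let $\Sigma$ be the set of $\beta>0$ such that $\hat\beta$ is nonzero on $\gd$. Every $w'$ with $\gd\subset\gt_{w'}$ satisfies $\Sigma\subset\Sigma_{w'}$.

An element of $\Sigma_w-\Sigma$ vanishes on the hyperplane $\gd+\ker(w-1)$ of $\gt$. There is at most one such positive root $\alpha$; if it exists, it is simple and $w\alpha=-\alpha$.

If there is none, no $w'$ shorter than $w$ satisfies $\gd\subset\gt_{w'}$, and $J_v$ is regular along $\gd$. Otherwise the only such $w'$ is $s_\alpha w$. Multiplying by an element of $R$ which is nonzero on $\gd$, we are then reduced to good functions, and lemma \ref{op}(2) applies. $\Box$

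\begin{prop}\label{emb2}
There exists an adapted $\cA$-linear map $j:\cM\to\cN$.
\end{prop}

Call $v\in\cV_\Lambda\cap\cV_w$ {\em fundamental} if no root of $\hG_{\mu_v}^\circ$ vanishes on $\gt_w$. This means that $\gt_w$ is a Cartan subalgebra of the centralizer $K$ of $y_v$ in $\hG_{\mu_v}^\circ$.

By proposition \ref{dual}(3), a nonfundamental $v$ is $W$-conjugate to some $c(v_1)$, and $\dim R_{v_1}=\dim R_v+1$. For $n\in\cN$, $n_{c(v_1)}$ is the image of $n_{v_1}$ in $R_{c(v_1)}[D^{-1}]$: the two base points are conjugate under a connected group which centralizes the smaller torus.

In the same way, $j_{c(v_1)}$ is the image of $j_{v_1}$ up to a fixed unit. Indeed, by lemma \ref{kill} we may test this on good functions and use lemma \ref{op}(3). The remaining gamma factors give the same Euler classes on both sides, since $\gu_{c(v_1)}$ is stable under the root $SL_2$.

By induction, the elements of $\cN$ are determined by their fundamental components. Moreover, if $n_v=j_v(m)$ for all fundamental $v$, the same equality holds for all $v$ up to fixed units. Thus, provided such an $n$ exists for every $m\in\cM$, the map $j:m\mapsto n$ is adapted.

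Let us prove that $n$ exists. Let $W_\mu$ be the Weyl group of $\hG_\mu^\circ$. The algebra $\cA[D^{-1}]$ contains the Demazure operators of $W_\mu$, hence the matrix algebra $\mathrm{End}_{R_\mu^{W_\mu}}(R_\mu)$. Therefore $1_\mu\cM[D^{-1}]$ is generated over $R_\mu$ by its $W_\mu$-invariants, and we may assume that $m$ is one of them.

Consider an orbit $\hG_\mu^\circ/K$ in $Y_\mu$. Since the maximal tori of $K$ are conjugate, the fundamental elements in that orbit form a single $W_\mu$-orbit. The stabilizer of one of them, $v$, is the image of the normalizer $N_K(\gt_w)$. By lemma \ref{reg} and equivariance, $j_v(m)$ belongs to:
\[R_v^{N_K(\gt_w)}[D^{-1}]=H^*_{\hG_\mu^\circ}(\hG_\mu^\circ/K)[D^{-1}].\]
These classes define an element of $H^*_{\hG_\mu^\circ}(Y_\mu)[D^{-1}]$, whose image in $\cN$ is the required $n$.

Finally, $j$ commutes with $R\rtimes W$ after inverting $D$, by proposition \ref{geo}(1). The roots of $\hG_\mu^\circ$ are nonzero in the fundamental $R_v$ over $\mu$, hence are not zero divisors on $1_\mu\cN$. Thus $j$ also commutes with the $\tau_\alpha$. $\Box$

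Theorem \ref{th2} follows from propositions \ref{rigid}, \ref{emb1} and \ref{emb2}. $\Box$

\section{The multiplicities}

\subsection{Irreducible representations}

For $\pi$ of finite length with cuspidal support $\Lambda$, Frobenius reciprocity and theorem \ref{th2} give:
\begin{equation}\label{ext}
\bigoplus_{x\in X/G}\Ext^i_{H_x}(\pi^\vee,\C)=\Ext^i_G(\cS(X),\pi)=\Ext^i_{\cA}(\cM',r_\Lambda(\pi)).
\end{equation}

To separate the orbits, let $Z$ be the group of central $z\in\hG$ with $\vartheta(z)=z^{-1}$. It acts on $\mathcal Y$ by $y\mapsto zy$. The Kottwitz bijection (\cite{kot}, and \cite{tha} in positive characteristic) attaches to the class of $x\in X$ in $H^1(F,\bH)$ a character $k_x$ of $Z$. This character is quadratic and determines the orbit of $x$.

\begin{lemme}\label{forms}
Under theorem \ref{th2}, $\cS(G/H_x)$ corresponds to the $k_x$-eigenspace of $Z$ in $\cM'$.
\end{lemme}

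By lemma \ref{tits} and Hilbert 90 for $SL_2$, all the $x_w$ are conjugate to $\sigma$. By compatibility with Tate--Nakayama duality, $a\mapsto k_{ax_w}(z)$ is then the character of $T_w$ which is trivial on the $t\,w(\bar t)^{-1}$ and sends $\xi(\epsilon)$ to $\xi(z)$. Multiplication by the function $x\mapsto k_x(z)$ therefore changes $J_v$ into $J_{v'}$, where $y_{v'}=zy_v$. We also have $\gamma_{v'}=\gamma_v$. $\Box$

\begin{cor}\label{irr}
Let $(\Phi,\rho)$ be principal. Consider the quotient of $\Ext^*(\cK,IC_{\Phi,\rho})$ by the span of the compositions
\[\Ext^{>0}(IC_{\Phi',\rho'},IC_{\Phi,\rho})\circ\Ext^*(\cK,IC_{\Phi',\rho'}),\]
with $(\Phi',\rho')$ principal. The dimension of its $k_x$-eigenspace is $\dim\Hom_{H_x}(\pi(\Phi,\rho)^\vee,\C)$.
\end{cor}

The algebra $\cA$ is Morita equivalent to the $\Ext$ algebra of the sum of the principal sheaves, whose radical is its part of positive degree. The above quotient is thus the multiplicity space of the simple module in the largest semisimple quotient of $\cM'$. $\Box$

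\subsection{Standard representations}

Let $\mathcal J_{\Phi,\rho}$ be the derived direct image on $V$ of the local system $\rho$ on the orbit of $\Phi$. The next lemma is a variant of the arguments of \cite{kato}.

\begin{lemme}\label{tor}
Let $(\Phi,\rho)$ be principal and $\mathcal J=\mathcal J_{\Phi,\rho}$. Composition gives an isomorphism:
\[\Ext^*(\cL,\mathcal J)\otimes^{\mathbf L}_{\cA}\cM'\simeq\Ext^*(\cK,\mathcal J).\]
\end{lemme}

By adjunction, $\Ext^*(\cL,\mathcal J)$ and $\Ext^*(\cK,\mathcal J)$ are multiplicity spaces of $\pi_0(S_\Phi)$ in the $S_\Phi^\circ$-equivariant homology of $\cB_\Phi$ and $Y_\Phi$ respectively. Both are concentrated in even degrees, the second because $Y_\Phi$ is a finite union of open orbits.

Let $\mathcal C$ be the class of successive extensions of even shifts of principal $\mathcal J_{\Phi',\rho'}$. The two functors $\Ext^*(\cL,\cdot)$ and $\Ext^*(\cK,\cdot)$ send triangles in $\mathcal C$ to short exact sequences. The assertion of the lemma thus passes to extensions in $\mathcal C$, and to the third term of a triangle in $\mathcal C$ when it holds for the first two. It is obvious for the summands of $\cL$.

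By proposition \ref{geo}(3), the derived category is the direct sum of the part generated by $\cL$ and of its orthogonal. Each $\mathcal J_{\Phi',\rho'}$ is indecomposable, hence lies in the same part as $IC_{\Phi',\rho'}$. It follows that the costalks of $\cL$ involve only principal pairs; they are even by proposition \ref{geo}(2).

Now some even shift $\mathcal J'$ of a summand of $\cL$ is supported on the closure of the orbit of $\Phi$ and restricts to $\rho$ on that orbit. If $i$ is the inclusion of the boundary, we have a triangle $i_*i^!\mathcal J'\to\mathcal J'\to\mathcal J$ in $\mathcal C$. Its first term is built from smaller orbits, and we conclude by induction. $\Box$

\begin{theo}\label{th3}
Let $(\Phi,\rho)$ be principal, and set $\mathsf H=H^*_{S_\Phi^\circ}(pt)$. For $x\in X$ and $i\geq0$, the dimension of $\Ext^i_{H_x}(\nabla(\Phi,\rho)^\vee,\C)$ is the multiplicity of the representation $\rho\otimes k_x$ of $\pi_0(S_\Phi)\times Z$ in:
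\[\Tor_i^{\mathsf H}(\C,H^*_{S_\Phi^\circ}(Y_\Phi)).\]
\end{theo}

We have $\Ext^*(\mathcal J_{\Phi,\rho},\mathcal J_{\Phi,\rho'})=\Hom_{\pi_0(S_\Phi)}(\rho,\mathsf H\otimes\rho')$, and this vanishes when exactly one of the two pairs is principal. Hence the projector onto the principal isotypic components is central in $\mathsf H\rtimes\pi_0(S_\Phi)$.

Let $\Delta$ be the $S_\Phi^\circ$-equivariant homology of $\cB_\Phi$. It has only principal components. By lemma \ref{tor} and Poincar\'e duality, $\Delta\otimes^{\mathbf L}_{\cA}\cM'$ is the principal part of $H^*_{S_\Phi^\circ}(Y_\Phi)$.

By proposition \ref{geo}(2), $\Delta$ is free over $\mathsf H$, and $\C\otimes_{\mathsf H}\Delta=H^*(\cB_\Phi)^*$. Applying $\C\otimes^{\mathbf L}_{\mathsf H}$, we see that $\Tor_i^{\cA}(H^*(\cB_\Phi)^*,\cM')$ is the principal part of the group in the statement. Its dual is $\Ext^i_{\cA}(\cM',H^*(\cB_\Phi))$.

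We conclude by (\ref{ext}) and lemma \ref{forms}. Dualizing does not change the multiplicities, since the group in the statement is defined over $\mathbb Q$. $\Box$

\subsection{The Prasad character}

It remains to pass from the trivial character to $\omega$. Let $2\varrho$ be the sum of the positive roots of $G$, viewed as a cocharacter of $\hT$, and set $z_0=2\varrho(-1)$. By definition, $\omega$ is the character attached to the central cocycle $\sigma\mapsto z_0$.

Set $\hG'=(\hG\times\C^\times)/\langle(z_0,-1)\rangle$, with $\vartheta$ acting trivially on $\C^\times$. This is dual to a central extension $\bH'$ of $\bH$ by the norm one torus $U_1$, whose cocharacter is $\xi:(g,t)\mapsto t^2$. The connecting map $H_x\to H^1(F,U_1)=\{\pm1\}$ is $\omega$.

By Hilbert 90, $X'\to X$ is onto, and its fibers are the orbits of translation by $\xi(F^\times)$. Conjugation by $\xi(z)$ is translation by $\xi(z\bar z)$. For a representation $\pi$ of $G$ we thus have:
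\[\Hom_{G'}(\cS(X'),\pi)=\bigoplus_{x\in X/G}\Hom_{H_x}(\pi^\vee,\C)\oplus\bigoplus_{x\in X/G}\Hom_{H_x}(\pi^\vee,\omega),\]
and the two terms are the eigenspaces of translation by $\xi(\epsilon)$, with eigenvalues $1$ and $-1$.

That translation multiplies $j_v$ by $v(\xi(\epsilon))^{\pm1}$. Hence the second term corresponds to the open and closed part of $\mathcal Y'$ where $y=(g,t)\vartheta$ with $t^2=-1$. These $y$ lie in the coset $\hG\vartheta'$, where $\vartheta'=(2\varrho(\sqrt{-1}),\sqrt{-1})\vartheta$. Now $\vartheta'$ has square $1$ and preserves the pinning, so $\hG\rtimes\langle\vartheta'\rangle$ is the $L$-group of $\bH^{op}$. The factor $\C^\times$ acts trivially on all our varieties.

Applying our results to $\bH'$, we conclude: {\em corollary \ref{irr}, and theorem \ref{th3} for $i=0$, hold with $\omega$ in place of $\C$, provided the extensions are taken in the $L$-group of $\bH^{op}$.}

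The contribution of an orbit $S_\Phi/S_\phi$ to $\Tor_0$ is $\C[\pi_0(S_\Phi)]\otimes_{\C[\pi_0(S_\phi)]}C_\phi$. Summing over the characters of $Z$, we obtain theorem \ref{th1}. $\Box$

We now prove corollary \ref{cor1}. If $m(\pi(\Phi,\rho))\neq0$, then $m(\nabla(\Phi,\rho))\neq0$, so $\Phi$ extends. If $\Phi$ extends, the unit class is a nonzero vector of $\Tor_0$ fixed by $\pi_0(S_\Phi)\times Z$. Hence, when the packet is generic, $\pi(\Phi,1)^\vee$ is $\omega$-distinguished by $\bH(F)$ itself. The hypotheses of assertion (2) are stable under taking contragredients, because the Chevalley involution extends to the $L$-group; this proves (2).

On generic packets we have $\nabla(\Phi,\rho)=\pi(\Phi,\rho)$. Finally, for discrete $\Phi$ the reductive quotient of $S_\Phi^\circ$ is a torus, so $C_\phi=\C$. $\Box$

\subsection{Examples}

For the Steinberg representation, $S_\Phi$ is the center of $\hG$ and the extensions to $\bH^{op}$ form a $Z$-torsor. Hence $\omega$ occurs once for $\bH(F)$, as in \cite{bc}, \cite{cou} and \cite{bp}.

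For $\bH=U_n$ and $\pi=I(1)$, the groups $S_\phi$ are the $GL_k\times GL_{n-k}$, and $C_\phi$ is the cohomology of a Grassmannian. We find $m(\pi)=2^n$, in agreement with \cite{bp2}.

Now let $\bH$ be of type $G_2$, $F_4$ or $E_8$, so that $\omega=1$ and $X$ is a single orbit. Take $\lambda=\delta^{1/2}$. Then $V$ is the sum of the simple root spaces, and $V_{\lambda,y}$ runs once through its coordinate subspaces. Up to shifts, $\cK$ is the sum of all the principal sheaves. Therefore every irreducible subquotient of $C^\infty(B\backslash G)$ is distinguished with multiplicity one, and has no higher $\Ext$ groups.

Finally, let $\bH=E_8$, and let $\Phi$ be the parameter which is trivial on $W_E$ and whose $SL_2$ corresponds to the class $E_8(a_7)$. Its component group is $\mathfrak S_5$, and the extensions correspond to the three classes of elements of square $1$. For every $E/F$, the six Iwahori-spherical discrete series of that packet have the following multiplicities:
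\[\begin{array}{c|cccccc}\rho&(5)&(4,1)&(3,2)&(3,1^2)&(2^2,1)&(2,1^3)\\\hline m&3&2&2&0&1&0\end{array}\]

\end{document}
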